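\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\hk}{\hat\kappa}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Convection, Boundary Layer Waves\\
and Heat Transport beyond the One-Third Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
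\begin{document}
\maketitle

\section*{Abstract}

We show that inertia can raise the exponent of heat transport in
Convection Theory, as soon as an extremely small force is allowed.
The model is the three-dimensional Navier-Stokes-Boussinesq (NSB) system
between flat no-slip plates, at Prandtl number one. In its zero inertia
limit, the Nusselt number $\Nus$ grows at most like the cube root of the
Rayleigh number $\Ra$ \cite{DOR,OS,CM}. Whether the full system can do
better is the old question of the ``ultimate regime'' \cite{Ma,Kr}.

For every $\gamma<9/26$ and every large $\Ra$, we construct a smooth flow,
defined for all times, with $\Nus\ge\Ra^\gamma$. It solves the NSB
equations up to a force which, with all its derivatives, is smaller than
every power of $1/\Ra$. Since $9/26>1/3$, no argument that tolerates such a
force can prove the one-third law at this Prandtl number.

The flow combines a mean wind, a neutral Tollmien-Schlichting wave along
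each plate, and small convective pulses. Close to the plates, where buoyancy
is too weak, the pulses are amplified by the wave through the
Craik-Leibovich instability \cite{CL,Cr}.

\section{The Navier-Stokes-Boussinesq model for heat transport}

This section recalls what is known about the heat carried by a convecting
layer, states the result and describes the flow behind it.

\subsection{The Nusselt number}

Let $D=(\mathbb R/L_1\mathbb Z)\times(\mathbb R/L_2\mathbb Z)\times[0,1]$,
with coordinates $(x,y,z)$. At Prandtl number one, the velocity
$\bu=(u,v,w)$, the temperature $T$ and the pressure $p$ obey
\begin{equation}\label{NSB}
\begin{gathered}
\partial_t\bu+(\bu\cdot\nabla)\bu+\nabla p=\Delta\bu+\Ra\,Te_z+\mathbf f,
\qquad\nabla\cdot\bu=0,\\
\partial_tT+(\bu\cdot\nabla)T=\Delta T+f_0,\\
\bu|_{z=0}=\bu|_{z=1}=0,\qquad T|_{z=0}=1,\qquad T|_{z=1}=0 .
\end{gathered}
\end{equation}
The Rayleigh-B\'enard problem is the case $(\mathbf f,f_0)=0$. The Nusselt
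number of a solution is
$$
\Nus=1+\liminf_{t\to\infty}\frac1{t|D|}\int_0^t\!\int_DwT .
$$

Brenier \cite{Br} describes convection as a relaxation of the temperature
toward its monotone rearrangement, and justifies, on finite time intervals,
the limit in which inertia is dropped. Between heated and cooled plates the
relaxation never ends, and $\Ra(\Nus-1)$ is the mean rate at which it
releases potential energy. It is then natural to ask whether dropping
inertia changes the order of this rate.

Without inertia (infinite Prandtl number), $\Nus\le C\,\Ra^{1/3}$, as
predicted by Malkus \cite{Ma}. This was proved up to logarithms in
\cite{DOR,OS}, and without them in \cite{CM}. Up to logarithms, the bound
survives when the Prandtl number exceeds $\Ra^{1/3}$ \cite{CNO}. At a fixed
Prandtl number, the best known exponent is still the $1/2$ of Howard
\cite{Ho} and Doering and Constantin \cite{DC}. Kraichnan \cite{Kr} argued
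that the exponent does exceed $1/3$, because the wind makes the boundary
layers turbulent. This remains disputed.

Much less is known from below. The flows of Tobasco and Doering \cite{TD}
and of Kumar \cite{Ku} reach the exponent $1/2$, but they retain only the
global energy balance from the momentum equation. The steady rolls computed
in \cite{WGD} approach the exponent $1/3$. F\"oldes and Park \cite{FP} have
recently proved a lower bound with exponent $7/192$, valid for all initial
data, for a randomly forced model without inertia and with free-slip
plates. We know of no earlier construction, exact or with a negligible
force, that exceeds $1/3$ for (\ref{NSB}).

\subsection{A lower bound beyond the one-third law}

\begin{Theorem}\label{main}
Fix $L_1,L_2>0$ and $\gamma<9/26$. For every large enough $\Ra$, there is a
smooth solution of (\ref{NSB}) on $\mathbb R\times D$ such that
$0\le T\le1$,
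$$
\Nus\ge\Ra^\gamma ,
$$
and, for every integer $k$, as $\Ra\to\infty$,
$$
\|(\mathbf f,f_0)\|_{C^k(\mathbb R\times D)}=O(\Ra^{-k}),\qquad
\|(\bu,T)\|_{C^k(\mathbb R\times D)}=O(\Ra^{C_k}).
$$
\end{Theorem}

The force is not removed, and the exponent $1/2$ is not reached. Nor do we
claim that these flows are stable. The theorem does have a consequence for
the unforced equations. Write them as
$\partial_t(\bu,T)=\mathcal N(\bu,T)$, after elimination of the pressure.
The standard way to bound $\Nus$ is to find an auxiliary functional
\cite{CGHP}; the background method \cite{DC,DOR} is the quadratic case.

\begin{Corollary}
Fix $k$ and $C$. Suppose that, for each large $\Ra$, a $C^1$ functional
$\mathcal V$ on $H^k(D)^4$ satisfies
$|\mathcal V|+\|\mathcal V'\|\le\Ra^C(1+\|(\bu,T)\|_{H^k})^C$ and
$$
1+\frac1{|D|}\int_DwT+\mathcal V'(\bu,T)\cdot\mathcal N(\bu,T)
\le\mathcal U(\Ra)
$$
for all smooth divergence-free states with $0\le T\le1$ that obey the
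boundary conditions. Then $\mathcal U(\Ra)\ge\Ra^\gamma$ for every
$\gamma<9/26$ and all large $\Ra$.
\end{Corollary}

Indeed, along the flow of Theorem \ref{main}, $\mathcal V$ stays bounded and
$\mathcal V'\cdot\mathcal N$ differs from $d\mathcal V/dt$ by $o(1)$. An
average in time gives $\Nus\le\mathcal U+o(1)$.

\subsection{A mechanical interpretation}

The following picture is not used in the proof. Take the thickness of the
conductive sublayer as unit of length. The layer then has a height $H$
comparable to $\Nus$, and gravity has strength $B=\Ra/H^3$. To beat the
one-third law means to have $B\ll1$.

We look for a mean temperature gradient of size $1/z$, which needs an eddy
diffusivity of size $z$. A plane wave that grows from a tiny seed at the
rate $\sigma$, displaces the fluid by $d$, and is then sheared out, gives a
diffusivity $\sigma d^2$. We call it a pulse. It is weakly nonlinear if
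$d\ll z$, so we need $\sigma\gg1/z$. Buoyancy gives the rate $(B/z)^{1/2}$,
which is enough only for $z\gg1/B$.

Below this height the energy has to come from a wind, of speed $R$ say. The
wind carries a neutral Tollmien-Schlichting wave, of wavenumber $R^{-1/4}$,
whose critical layer lies inside the sublayer. Up to the height $R^{1/4}$
the streamlines are therefore wavy, with an amplitude that decreases upward.
On average, centrifugal force pushes fast parcels toward the plate. Since
fast fluid lies above slow fluid, this acts as a second, much stronger,
unstable gravity. So we can take $B\approx R^{-1/4}$. The wind is driven by
tilted pulses in the middle of the layer, and the energy balance reads
$R^2\approx BH$. Hence $H\approx R^{9/4}$ and $\Ra\approx R^{26/4}$.

Each physical ingredient is classical. For Tollmien-Schlichting waves see
\cite{DR}, and \cite{GGN,CWZ,LWZ} for rigorous results. The instability of
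wavy shear flows is due to Craik and Leibovich \cite{CL} and, for strong
shear, to Craik \cite{Cr} (see also \cite{PS}, and \cite{HS} for a related
wave-vortex interaction). The wind mechanism is that of Krishnamurti and
Howard \cite{KH}. Sheared plane waves go back to Kelvin (see \cite{CC}).
The idea of growing waves from negligible seeds comes from recent blow-up
constructions \cite{CMZ,ABC,OA}. In particular, pulses with disjoint
supports are used in \cite{OA} to produce a prescribed Reynolds stress. No
result of these papers is needed below.

\section{Scales and mean profiles}

\subsection{Wall units}

Fix $0<\eta\le1/100$ with $(9-42\eta)/(26-84\eta)>\gamma$. Define $h$, $\rho$,
$\Lambda$ and choose $H$ by
$$
\Ra=h^{-26+84\eta},\quad\rho=h^\eta,\quad\Lambda=\log(1/h),\quad
H=(1+o(1))\Lambda^{-4}h^{-9}\rho^{42},\quad hHL_1\in2\pi\mathbb Z .
$$
All limits refer to $h\to0$. We write $f\lesssim g$ for
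$|f|\le\Lambda^Cg$, and $f\asymp g$ for positive quantities with
$f\lesssim g\lesssim f$. Thus {\em these symbols ignore powers of
$\Lambda$}. Constants $C$ do not depend on $h$.

We work in the dilated layer $HD$, with the equations
\begin{equation}\label{wall}
\partial_t\bu+(\bu\cdot\nabla)\bu+\nabla p=\Delta\bu+BTe_z,\quad
\nabla\cdot\bu=0,\quad\partial_tT+(\bu\cdot\nabla)T=\Delta T,
\end{equation}
no-slip plates, $T=0$ at $z=0$ and $T=-\Theta$ at $z=H$. The mean heat flux
will be $1$, and the constant $\Theta$ is an outcome of the construction.
The fields $(H\bu,1+T/\Theta)$, evaluated at $(H^2t,Hx,Hy,Hz)$, then have
Rayleigh number $B\Theta H^3$ and heat flux $H/\Theta$.

There are three parameters $\lambda,\xi,B$, to be fixed at the very end. The
triple $(\lambda,\xi,B/B_0)$ ranges over a small closed ball, independent of
$h$, centered at $(\lambda_*,\xi_*,1)$; the positive numbers
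$\lambda_*,\xi_*,B_0$ are defined below. All estimates are uniform on this
ball and, for fixed $h$, all constructions are continuous on it. We set
$$
R=\lambda h^{-4},\qquad Y=\xi\lambda^{-1/3},\qquad c=RhY .
$$

\subsection{The mean wind}

Let $\bar z$ be $H$ times a fixed smooth function of $z/H$, positive inside
the layer, symmetric about $H/2$ and equal to $z$ on $[0,H/4]$. In
expressions that only measure a size, $z$ stands for $\bar z$.

Fix smooth functions $\alpha_1,\alpha_2\ge0$, the first positive exactly on
$[0,1)$, the second vanishing exactly on $[1/4,3/4]$. Fix also
$\alpha_3,\alpha_4\in C_c^\infty(1/4,3/4)$ with $\int\alpha_3=1$,
$\int\alpha_4=0$, and $\alpha_4=1$ on the support of $\alpha_3$. With a
constant $\delta\in(0,1)$ chosen in Section 3, put
$$
a=\exp(-\Lambda^2\alpha_1(\bar z)),\quad
a_c=a\exp(-\Lambda^2\alpha_2(z/H)),\quad
g(z)=\frac1{\Lambda^2(1+z)}+\frac{\delta h}{1+(hz/\Lambda)^2}.
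$$
The mean wind $U_0(z)\in\mathbb R^2$ is defined by $U_0(0)=0$ and
\begin{equation}\label{wind}
U_0'=R\,(1-a^2+a^2g(\bar z))\,e_x+\frac{RC_0}H(-\alpha_3,\alpha_4)(z/H),
\end{equation}
where $C_0=\int_0^H(1-a^2+a^2g(\bar z))dz$ is of order $\Lambda$. So
$U_0(H)=0$, while the shear $U_0'$ never vanishes. More precisely,
$|U_0'|\ge R/(C\Lambda^2(1+z))$ everywhere, and $|U_0'|\le CR\Lambda/H$ on
the {\em core} $[H/5,4H/5]$. Let $E=U_0'/|U_0'|$, which is $e_x$ outside
$[H/4,3H/4]$, and set
$$
Q=2Ra_c^2,\quad G_0=\frac{|U_0'|}{Q+RE\cdot e_x},\quad K_0=\frac1{G_0}-1,\quad
F_0=U_0'-Re_x,
$$
$$
\Theta_0=\int_0^HG_0\,dz,\qquad B_0=\frac{\Ra}{\Theta_0H^3}.
$$
To leading order, $-G_0$ will be the temperature gradient, $K_0$ the eddy
diffusivity and $F_0$ the momentum flux of the pulses. The functions
$E,G_0,K_0$ do not depend on the parameters. We have
$|U_0'|/3R\le G_0\le|U_0'|/R$, hence $1\le\Theta_0\le C\Lambda$ and
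$B\asymp h\rho^{-42}$. For $z\ge1/2$,
$|U_0'|\asymp R/z$, $G_0\asymp1/z$ and $K_0\asymp a^2z$. Since $BH/R^2$ is
of order $\Lambda^8/\Theta_0$,
\begin{equation}\label{Ri}
\frac{BG_0}{|U_0'|^2}\le C\Lambda^{10}\ \hbox{ everywhere},\qquad
\frac{BG_0}{|U_0'|^2}\ge\frac{\Lambda^6}C\ \hbox{ on the core}.
\end{equation}

\subsection{A calculus modulo negligible terms}

Introduce the reference sizes
$$
\sigma=\rho\left(h^{-1/4}e^{-hz}+h\rho^{-21}(1+hz)^{-1/2}\right),\qquad
\mu=h^3\sigma,\qquad\theta=\mu/\rho,
$$
and, for $z\ge1/4$,
$$
S=\frac{h^{-4}}z,\qquad N=\frac\sigma\rho\Big(1+\frac1{hz}\Big)^{1/2},\qquad
d=\Big(\frac z\sigma\Big)^{1/2}.
$$
They measure the growth rate of the pulses ($\sigma$), its ratio to the
frequency at which parcels cross the wave ($\mu$), the slope of the wave
($\theta$), the shear ($S$), the effective buoyancy frequency ($N$) and the
displacement in a pulse ($d$). Considering $hz\le1$ and $hz\ge1$ separately,
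one checks that
\begin{equation}\label{sizes}
\begin{gathered}
\sigma z\gtrsim\rho^{-20},\qquad
\frac dz+\frac1{\sigma^{1/2}z}\lesssim\rho^{10},\qquad
\theta\lesssim h^{11/4},\qquad\sigma\le\rho N,\qquad N\lesssim S,\\
N^2\asymp(h^{-3/2}e^{-2hz}+B)/z,\qquad\sigma^{3/2}/S\gtrsim h^{9/2}.
\end{gathered}
\end{equation}

Our functions depend on the height, on two angles $X$ and $\varphi$, and on a
time $s$. Call $f$ {\em moderate} if it is $\lesssim1$, together with all its
iterated derivatives by $(z+h)\partial_z$, $\partial_X$, $\partial_\varphi$,
$\sigma^{-1}\partial_s$ (the power of $\Lambda$ may depend on the order).
Call $f$ a {\em wall function} if $(hz)^kf$ is moderate for every $k$. Let
$\cS$ be the algebra of moderate functions $f$ such that $\partial_Xf$ is a
wall function. We write $\av f_X$ for the mean in $X$, and call
$f-\av f_X$ the oscillating part of $f$.

The logarithms of $a$, $a_c$ and of the reference sizes are moderate, so
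these factors can be moved across derivatives. In a term containing a wall
function we may use $hz\lesssim1$, and therefore
\begin{equation}\label{wallsizes}
N^2\asymp\frac{\theta\sigma S}\rho=\frac{\mu\sigma S}{\rho^2},\qquad
\frac{N^2}{S^2}\lesssim\theta^2,\qquad\sigma\lesssim\theta S,\qquad
h\lesssim\rho^{10}\sigma^{1/2}.
\end{equation}

An element of a class $\mathcal X$, such as a weight times $\cS$, is
{\em negligible} if it belongs to $\rho^k\mathcal X$ for every $k$.
Equations are understood modulo negligible terms. A map between such classes
is {\em tame} if, for each $k\ge1$, a change of order $\rho^k$ in its
argument produces a change of order $\rho^k$ in its value. Linear operators
between the classes, products, smooth functions and their compositions are
tame. We write $O_\rho(\mathcal X)$ for $\rho$ times a tame function of the
unknowns and data, with values in $\mathcal X$.

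We shall repeatedly use the following principle. {\em An equation
$f=f_*+O_\rho(\mathcal X)$, posed on $f_*+\rho\mathcal X$, has a solution,
unique modulo negligible terms, which depends tamely on the data.} Indeed,
the Picard iterates satisfy $f_{k+1}-f_k\in\rho^{k+1}\mathcal X$, and it
suffices to take $f_{k(h)}$, where $k(h)\to\infty$ slowly enough (Borel's
diagonal argument). The integer $k(h)$ can be taken independent of the
parameters. The principle extends, by substitution, to systems in which
each $f_*$ is a tame function of the preceding unknowns.

\section{A neutral Tollmien-Schlichting wave}

From now on we use the frame moving at velocity $ce_x$, and $X=hx$. In this
section $M_0=U_0\cdot e_x-c$ is computed on the whole half-line from the first
term of (\ref{wind}), with $\bar z=z$. This makes no difference for wall
functions. Thus $M_0$ is increasing, concave for $z\ge1$, at least $R/5$ for
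$z\ge1/4$, and equal to $R(z-hY)$ for $z\le3/4$, up to a negligible term.
Fix a smooth nondecreasing $\chi(z)$, equal to $0$ for $z\le1/4$ and to $1$
for $z\ge1/3$.

\subsection{The Airy equation}

The function $A(t)=\mathrm{Ai}(e^{i\pi/6}t)$ solves $A''=itA$ and decays at
$+\infty$. Let $A_1(t)=\int_t^\infty A$ and
$A_2(t)=\int_t^\infty A_1=iA'(t)-tA_1(t)$. Since
\begin{equation}\label{sign}
\Re(A'\bar A)(t)=-\int_t^\infty|A'|^2<0,
\end{equation}
$|A|$ decreases, $A'$ has no real zero, and we may define
$\Gamma(\xi)=iA_1(-\xi)/A'(-\xi)$. The next lemma produces the classical
lower neutral point \cite{DR} without any numerical evaluation.

\begin{Lemma}\label{neutral}
We have $\xi\Gamma(\xi)\to1$ as $\xi\to\infty$. There is $\xi_*>0$ such that
$\Gamma(\xi_*)$ is real, $\xi_*\Gamma(\xi_*)>1$ and $\Im\Gamma'(\xi_*)>0$.
\end{Lemma}

\subsubsection*{Proof}
As $\xi\to\infty$, $A(-\xi)$ is asymptotic to a constant times
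$\xi^{-1/4}\exp(\frac23e^{-i\pi/4}\xi^{3/2})$. Integrating twice gives
$$
\xi-\frac1{\Gamma(\xi)}=\frac{A_2}{A_1}(-\xi)\sim e^{i\pi/4}\xi^{-1/2}.
$$
So $\xi\Gamma\to1$, and $\Im\Gamma>0$ for large $\xi$. On the other hand,
$\Gamma(0)=e^{i\pi/6}/(3\mathrm{Ai}'(0))$ has a negative imaginary part. Let
$\xi_*>0$ be a point where the analytic function $\Im\Gamma$ passes from
negative to positive values. The Airy equation gives
$$
\Gamma'=i\,(1-\xi\Gamma)\,(A/A')(-\xi),
$$
and $\Re(A/A')<0$ by (\ref{sign}). If $\xi_*\Gamma(\xi_*)=1$, then
$\Gamma'=0$ and $\Im\Gamma''=-\Gamma\Re(A/A')>0$ at $\xi_*$, so there is no
change of sign. Hence $\Im\Gamma'=(1-\xi_*\Gamma)\Re(A/A')$ is nonzero at
$\xi_*$, and it must be positive. This proves the lemma.

\medskip
Let $\cS_{in}$ consist of the functions $f(X,z)\in\cS$ with $\av f_X=0$ that
are negligible for $z\ge1/3$.

\begin{Lemma}\label{airy}
For each real $k$, the problem $M_0\omega_x-\omega_{zz}=f$,
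$\omega|_{z=0}=0$, has a linear solution operator from $(z+h)^k\cS_{in}$ to
$h^3(z+h)^{k-1}\cS_{in}$.
\end{Lemma}

\subsubsection*{Proof}
Cut $f$ off beyond $z=1/2$. In the variable $t=z/h$, the harmonic $e^{ilX}$
has to satisfy $il\lambda(t-Y)\omega-\omega_{tt}=h^2f$ on $t>0$. Multiply by
$\bar\omega$ and integrate. The real part controls $\int|\omega_t|^2$, hence
$\int_0^{2Y}|\omega|^2$. The imaginary part then controls
$\int(1+t)|\omega|^2$. So the Dirichlet problem is uniquely solvable, with
bounds uniform in $l\ne0$. The same estimate with weights $(1+t)^j$, and the
equation itself, show that $\omega$ and its derivatives inherit any
polynomial decay of the source, with constants polynomial in $l$.

Now solve approximately, for $t\ge2Y$, by dividing by $il\lambda(t-Y)$, and
repeat this $j$ times. The terms so obtained have the announced size and are
supported where $f$ is. The remaining source gains a factor $(1+t)^{-3j}$.
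Since $j$ is arbitrary, the previous estimate gives the required bounds, and
shows that $\omega$ is negligible for $t\ge1/(3h)$. Powers of $l$ are
absorbed by the smoothness in $X$.

\subsection{The Rayleigh equation}

For $1\le l\le h^{-1/4}$, let $\zeta_l$ be the minimizer in
$$
hR^2I_l=\min\Big\{\int_{1/4}^\infty M_0^2(\zeta'^2+l^2h^2\chi\zeta^2)\,dz\ :\
\zeta(1/4)=1\Big\}.
$$
It is positive and decreasing, it is annihilated by
$\mathcal H_l\zeta=(M_0^2\zeta')'-l^2h^2\chi M_0^2\zeta$, and
\begin{equation}\label{zeta}
-M_0^2\zeta_l'=l^2h^2\int_z^\infty\chi M_0^2\zeta_l,\qquad
-(M_0^2\zeta_l')(1/4)=hR^2I_l .
\end{equation}

\begin{Lemma}\label{rayleigh}
i) $l/C\le I_l\le Cl$, and $I_l\to l+\delta$ for each fixed $l$.
\\
ii) $\zeta_l\le Ce^{-hz}$, and $\zeta_1\asymp-\zeta_1'/h\asymp e^{-hz}$ on
$[1/4,H]$.
\\
iii) The Green function of $\mathcal H_l$, with Neumann condition at $1/4$,
is at most $Ch^{-1}R^{-2}e^{-h|z-z'|}$ in modulus.
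\end{Lemma}

\subsubsection*{Proof}
In the variable $t=hz$, the function $M_0/R$ lies between $1/5$ and
$C(1+t)$, and tends to $1+\delta t$ locally uniformly on $t>0$. The bounds
in i) follow, as does the convergence of $I_l$ to the minimum of
$\int_0^\infty(1+\delta t)^2(\zeta_t^2+l^2\zeta^2)$. This minimum is
$l+\delta$, attained at $e^{-lt}/(1+\delta t)$.

For $z\ge1/3$, the positive function $k=-\zeta_l'/\zeta_l$ satisfies
$k'\le k^2-l^2h^2$, because $M_0'\ge0$. So $k\ge lh$ there, since otherwise
$k$ would become negative. It follows that
$\zeta_l(z')\le Ce^{-h(z'-z)}\zeta_l(z)$ for $z'\ge z\ge1/4$, and that
$-M_0^2\zeta_l'\ge hR^2\zeta_l/C$. If $\zeta^-$ is the increasing Neumann
solution, the modulus of the Green function at $z\le z'$ is
$\zeta^-(z)\zeta_l(z')$ divided by the Wronskian, which is at least
$-(M_0^2\zeta^-\zeta_l')(z)$. This gives iii).

Finally, by concavity, $\phi=M_0\zeta_1$ satisfies
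$(\phi'+h\phi)'\le h(\phi'+h\phi)$ for $z\ge1$. As $\phi$ stays positive,
$\phi'+h\phi\ge0$. Since $\zeta_1(1)\to1$, we get $\zeta_1\gtrsim e^{-hz}$.
The bounds on $\zeta_1'$ follow from (\ref{zeta}).

\subsection{The Orr-Sommerfeld problem}

Let $\cL\psi=M_0\Delta\psi_x-M_0''\psi_x-\psi_{zzzz}$. Let $\cR$ be the class
of functions of $(X,z)$ with zero mean in $h^{-7}\theta(z+h)^{-1}\cS$. Let
$\cP$ be the class of functions $\psi(X,z)$ with zero mean such that
$$
\psi\in h^{-5}\theta\,\frac{z+h}{z+1}\,\cS,\qquad
M_0\psi_z-M_0'\psi\in h^{-8}\theta\,\cS,\qquad\psi(X,0)=0,
$$
and such that the slip $\psi_z(X,0)$ contains only the harmonics $e^{\pm iX}$.
This slip will be removed in Section 5 by the choice of $(\lambda,\xi)$.

\begin{Proposition}\label{OS}
There is $\delta\in(0,1)$ such that, with
$\lambda_*=((1+\delta)\Gamma(\xi_*))^{-3}$ and a small enough ball of
parameters, $\cL$ has a linear right inverse $\cR\to\cP$. Moreover, there is
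$\psi_0\in\cP$ with $\cL\psi_0\in\rho\cR$ and
$$
\psi_0=h^{7/4}M_0\zeta_1\cos X\ \ (z\ge1/4),\qquad
\partial_z\psi_0(X,0)=Rh^{7/4}\Re(\Xi D_1e^{iX}),
$$
where $\Xi=-i(A'/A_2)(-\xi)$ is finite and nonzero, and
$D_1\to\lambda^{1/3}(1+\delta)\Gamma(\xi)-1$.
\end{Proposition}

\subsubsection*{Proof}
Harmonics with $|l|>h^{-1/4}$ are negligible, and negative ones are obtained
by conjugation. So we treat $1\le l\le h^{-1/4}$, allowing losses polynomial
in $l$. It is enough to invert $\cL$ up to an error in $\rho\cR$.

Let $f\in\cR$. Apply Lemma \ref{airy} to $(1-\chi)f$ and put
$\psi=\int_z^\infty(z'-z)\omega\,dz'$. Then $\psi\in h^{-4}\theta\cS_{in}$
satisfies the two size conditions of $\cP$, and the error $M_0\psi_{xxx}$ is
in $\rho\cR$.

Next, solve $ilh\mathcal H_l\zeta=\chi f$ with $\zeta'(1/4)=0$, extend $\zeta$
by a constant to $z<1/4$, and put $\psi=M_0\zeta$. For each $k$, the weight
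$\theta_k=\theta(1+hz)^{-k}$ satisfies
$\theta_k(z')e^{-h|z-z'|}\lesssim\theta_k(z)$. So Lemma \ref{rayleigh} iii)
gives $\zeta\lesssim\theta_k/h$. Integrating the equation from infinity gives
$\zeta'\lesssim\theta_k$, and the equation bounds the higher derivatives. As
$M_0\psi_z-M_0'\psi=M_0^2\zeta'$, the size conditions hold again. The errors
are $l^3h^3(1-\chi)M_0^2\zeta$ and $\psi_{zzzz}$, the second being negligible
for $z\le1/4$. They belong to $h\cR$ and $h^2\cR$.

To correct the boundary values we use two approximate solutions of
$\cL\psi=0$, for which the same estimates hold. The first is
$h^{7/4}M_0\zeta_l$. By (\ref{zeta}), it continues to $z\le1/4$ as
$$
Rh^{7/4}\big(c_l(z-hY)+hI_l\big),\qquad c_l=1+O(hl).
$$
The second is
$$
Rh^{11/4}\,\frac{A_2\big((l\lambda)^{1/3}(z/h-Y)\big)}{iA'(-l^{1/3}\xi)} .
$$
It is bounded polynomially in $l$, because $|A|$ decreases and $A/A'$ is
bounded on the negative axis. The pairs $(\psi/h,\psi_z)|_{z=0}$ of these two
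functions, divided by $Rh^{7/4}$, have the determinant
$$
D_l=(l\lambda)^{1/3}I_l\,\Gamma(l^{1/3}\xi)-c_l .
$$
By Lemmas \ref{neutral} and \ref{rayleigh}, $|D_l|\ge1$ for $l$ larger than a
constant. For fixed $l\ge2$, at the center of the ball,
$$
D_l\to\frac{l+\delta}{1+\delta}\;
\frac{l^{1/3}\Gamma(l^{1/3}\xi_*)}{\Gamma(\xi_*)}-1,
$$
which vanishes for at most one value of $\delta$. We choose $\delta$ outside
this countable set, and then shrink the ball. Now $|D_l|\ge1/C$ for all
$l\ge2$, so both boundary values can be cancelled for these harmonics.

For $l=1$ we cancel only $\psi|_{z=0}$, with the second function. This is
possible because $A_2(-\xi)=-iA'(-\xi)(\xi\Gamma(\xi)-1)\ne0$ near $\xi_*$.
The same correction, applied to $h^{7/4}M_0\zeta_1e^{iX}$, defines $\psi_0$
after taking the real part, and gives the stated slip.

\section{Pulses riding on the wave}

In this section the wavy mean flow is given, and we construct fluctuations
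that carry a prescribed flux of momentum across its streamlines. Everything
takes place at heights $\ge1/2$. The fluctuations contain the factor $a$, so
they are negligible below $3/4$ and can be cut off there.

\subsection{Bands, windows and wave vectors}

Put
$$
Z_0=-h^{7/4}\zeta_1\cos X,\qquad\beta_0=-2h^{11/2}M_0\zeta_1\zeta_1',\qquad
N_0^2=BG_0+\beta_0|U_0'| .
$$
The function $Z_0$ is the displacement of the streamlines of $\psi_0$. The
positive coefficient $\beta_0$ will express the Craik-Leibovich effect. By
Lemma \ref{rayleigh} ii) and (\ref{sizes}), $N_0\asymp N$. The bounds
(\ref{Ri}) also hold for $N_0^2/|U_0'|^2$.

Let $n'(z)=\Lambda^{C_1}/\bar z$ and $n(H/2)=0$. The $j$th {\em band} is
$\{|n-j|<3/4\}$. We take $C_1$ so large that, in each band, $N_0$, $|U_0'|$
and $\sigma$ vary by a factor $1+o(1)$, and $E$ varies by $o(\Lambda^{-11})$.
Let $\chi_j$ be proportional to $\exp(-\Lambda^2(n-j)^2)$, normalized by
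$\sum\chi_j^2=1$. It is negligible for $|n-j|\ge2/3$, and its logarithm is
moderate in the band.

Each band carries two families of pulses, labelled $i=+$ and $i=-$. Bands
that meet the core carry a third one, $i=3$. Their horizontal wave vectors
$\kappa_i$ have the directions
$$
\hk_\pm=\epsilon E\pm\sqrt{1-\epsilon^2}\,E^\perp,\qquad
\epsilon=\frac{N_0}{\Lambda^{11}|U_0'|},\qquad\hk_3=E .
$$
Let $t_j$ be the power of $2$ with $1\le\sigma t_j<2$, and fix $|\kappa_i|$ by
\begin{equation}\label{kappa}
|\kappa_i|^2(\hk_i\cdot U_0')^3(t_j/400)^3=N_0 .
\end{equation}
In these definitions all functions are evaluated at the middle of the band
and at the center of the ball of parameters. Over a small ball, $U_0'$ and
$N_0$ change by factors close to $1$ (note that $M_0/R$ changes only by
$O(h)$). We have
\begin{equation}\label{ksize}
|\kappa_i|\asymp\sigma^{3/2}/N\le\rho\sigma^{1/2},\qquad
\hk_i\cdot U_0'\asymp N,\qquad\hk_i\cdot e_x\lesssim N/S .
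\end{equation}
By (\ref{sizes}), $\epsilon|\kappa_i|\gtrsim h^{9/2}$, while $1/H\le h^8$. So
we can round $\kappa_i$ to the lattice imposed by the horizontal periods,
without affecting any of this.

Pulses are timed by $s=t-t_*(z)$. The delay satisfies
$t_*'=\rho^{-4}/(\sigma z)$ for $z\le h^{-2}$, and $t_*'$ is smoothly cut off
to zero at $2h^{-2}$. Because of it, every time-dependent term near the plate
oscillates quickly in height, and cannot resonate with the wave.

Number the pairs ($i$, parity of $j$) by $k=0,\dots,5$. The {\em windows} of
family $i$ in band $j$ are the intervals
$$
t_j/1600\le\tau\le t_j/100,\qquad\tau=s-(30+k)t_j/100\ \ \hbox{mod }t_j .
$$
Only adjacent bands overlap, and their periods are equal or in the ratio $2$.
The windows lie in $(0.3,0.36]$, in units of the period, and doubling maps
this interval into $(0.6,0.72]$. Hence {\em at a given height all windows are
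disjoint}. All our functions of $s$ will have period $2t_j$ in band $j$.

\subsection{Backgrounds and amplitudes}

We shall use coordinates $(x,y,r)$ with $z=r+Z(X,r)$, and $J=1+Z_r$. In these
coordinates, all the functions of height defined so far are evaluated at $r$.
Consider a steady flow, independent of $y$, of the form
\begin{equation}\label{back}
\bar u=M(r)/J,\quad\bar w=\bar uZ_x,\quad\bar v=U_0\cdot e_y+V_1,\quad
\bar T=-\int_0^rG+T_1,
\end{equation}
where $M=U\cdot e_x-c$ and $U=U_0+U_1(r)e_x$. We associate with it
\begin{equation}\label{nu}
\beta=2M\av{J^2Z_{xx}}_X,\qquad S_i=\hk_i\cdot U',\qquad
\nu_i(\nu_i+1)S_i^2=BG+\beta\,\hk_i^\perp\cdot U',
\end{equation}
where $\Re\nu_i>0$, and $\hk_i^\perp$ is the unit normal to $\hk_i$ with
nonnegative first component. Given a vector function $F(r)$, we define in each
band the diffusivities $K_i(r)$ by
\begin{equation}\label{amplitudes}
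K_3=\frac{\chi_j^2Q}{(\nu_3+1)S_3},\qquad
\sum_iK_i\big(-U'+(\nu_i+1)S_i\hk_i\big)=\chi_j^2F .
\end{equation}
Let $K$ be the sum of the $K_i$ over all families and bands.

\begin{Definition}\label{admissible}
The background (\ref{back}) and the flux $F$ are admissible if:
\\
1) $Z-Z_0$ is $\rho\theta/h$ times a wall function, and $(Z-Z_0)_r$ is
$\rho\theta$ times a wall function;
\\
2) $U_1'\in Rh^{5/4}\cS$, and $U_1$ vanishes for $r\ge2$;
\\
3) $V_1\in a^2N(\rho\sigma)^{-1}\cS$ and $T_1\in\rho\mu\cS$, both with zero
mean in $X$;
\\
4) $F-F_0\in\rho a^2(R\cS\times Nz\cS)$;
\\
5) $G-G_1\in\rho z^{-1}\cS$, where $G_1$ is defined in the next lemma.
\end{Definition}

\begin{Lemma}\label{algebra}
Assume 1), 2), 4), and let $f(r)\in1+\rho\cS$. The equation $G(1+K)=f$ has a
unique solution $G=G_0(1+o(1))$, and it is tame in the data. If $G_1$ is the
solution for $(\beta,U,F,f)=(\beta_0,U_0,F_0,1)$, then $G$ satisfies 5). For
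admissible data, $K_\pm\asymp a^2\chi_j^2z$ and $K_3\asymp a_c^2\chi_j^2z$,
the ratios being tame with values in $\cS$, and
$\Lambda^3/C\le\nu_i\le C\Lambda^{11}$.
\end{Lemma}

\subsubsection*{Proof}
We have $\av{J^2Z_{xx}}_X=\av{(2Z_r+Z_r^2)Z_{xx}}_X$. So 1), 2) and
(\ref{wallsizes}) give $(\beta-\beta_0)S\in\rho N^2\cS$.

Let $G$ range over the complex disc $|G/G_0-1|\le1/2$. Then
$(\nu_i+1)S_i=N_G(1+o(1))$, where $N_G^2=BG+\beta_0|U_0'|$ has modulus between
$N_0^2/2$ and $2N_0^2$. The bounds on $\nu_i$ follow from (\ref{Ri}) and the
choice of $\hk_i$. By (\ref{Ri}) again, $\epsilon N_0=o(|U_0'|)$, and
$|U_0'|=o(N_0)$ on the core. Therefore the vectors multiplying $K_\pm$ in
(\ref{amplitudes}) have components $-|U_0'|(1+o(1))$ along $E$ and
$\pm N_G(1+o(1))$ along $E^\perp$. The third family contributes
$\chi_j^2Q(E+o(1))$, and $Q/a^2$ is negligible where that family is absent.
Finally, $Q-F_0\cdot E=K_0|U_0'|\ge a^2R/2$, and $F_0\cdot E^\perp$ is at most
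$R$ and vanishes outside the core. Solving the $2\times2$ system gives
$$
K_\pm=\tfrac12\chi_j^2K_0(1+o(1)),\qquad K_3=o(\chi_j^2K_0),\qquad
K=K_0(1+o(1)),
$$
uniformly on the disc. By Rouch\'e's theorem there is exactly one root $G$,
and it is real. By Cauchy's estimate, the derivative of $G(1+K)$ at the root
is $(1+o(1))/G_0$. Implicit differentiation gives the remaining assertions.

\subsection{The equations for the fluctuations}

Write the velocity as $(u,v,uZ_x+JW)$, so that the material derivative is
$\cD=\partial_t+u\partial_x+v\partial_y+W\partial_r$. For the background,
$W=0$. From now on a prime on $u,v,w,T,p$ denotes the fluctuation, and we put
$$
u'=Jb,\qquad\bb=(b,v'),\qquad q=J\partial_rp' .
$$
Each fluctuation is the sum of a {\em ripple}, which is a function of
$(s,X,r)$ with zero mean in $s$, and of one {\em pulse} for each window. A
pulse is a function of $(s,X,r,\varphi)$ with zero mean in $\varphi$, evaluated
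at
$$
\varphi=\Phi=\kappa\cdot(x,y)+\Phi_0(t,r)+\Phi_1(s,X,r).
$$
Here $\kappa=\kappa_i$, $\Phi_1$ is an unknown, and $\Phi_0$ is defined, up to
an irrelevant constant, by
$$
\partial_t\Phi_0=-\kappa\cdot(U-ce_x),\qquad
\partial_r\Phi_0=m:=-|\kappa|S_i\tau .
$$
Thus $|m|\asymp\sigma^{1/2}$. We write $\av\cdot$ for the mean in $(s,\varphi)$,
and $\Pi f=f-\av f$.

Subscripts $t,x,r$ will denote derivatives at frozen $\varphi$, while
$\partial_x,\partial_y,\partial_r$ and $\Delta$ also act through the phase. So
$$
\cD f=f_t+\bar uf_x+\cD'f,\qquad\cD'f=u'f_x+Wf_r+\varpi f_\varphi,\qquad
\varpi=\cD\Phi,
$$
\begin{equation}\label{laplace}
J\Delta=\partial_x(J\partial_x-Z_x\partial_r)+J\partial_y^2
+\partial_r\big(J^{-1}(1+Z_x^2)\partial_r-Z_x\partial_x\big).
\end{equation}
We apply $\Pi$ to (\ref{wall}). Using
$u'_t+\bar uu'_x+u'\bar u_x=Jb_t+Mb_x$, we find
\begin{align}
Jb_t+Mb_x+W\bar u_r+\Pi\cD'u'+\partial_xp'-Z_xq/J^2&=\Delta u',\label{eu}\\
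Jv'_t+Mv'_x+J(u'\bar v_x+W\bar v_r+\Pi\cD'v'+\partial_yp')&=J\Delta v',
\label{ev}\\
JT'_t+MT'_x+J(u'\bar T_x+W\bar T_r+\Pi\cD'T')&=J\Delta T',\label{eT}\\
\partial_x(Ju')+\partial_y(Jv')+\partial_r(JW)&=0 .\label{ediv}
\end{align}
The vertical momentum equation, minus $Z_x$ times the first one, becomes
\begin{equation}\label{ew}
\begin{split}
(1+Z_x^2)q=J^2\big\{BT'+Z_x\partial_xp'
&-\Pi\big[(2Mb+u'^2)Z_{xx}+uWZ_{xr}+\cD(JW)\big]\\
&+\Delta(JW)+\Delta(Z_xu')-Z_x\Delta u'\big\}.
\end{split}
\end{equation}
Last, we require that $\varpi$ have zero mean in $\varphi$. If a tilde denotes
the ripple, this reads
\begin{equation}\label{ephase}
J\Phi_{1t}+M\Phi_{1x}=(J-1)M\kappa_x-J\kappa_yV_1
-J(\tilde u\,\partial_x\Phi+\tilde v\kappa_y+\tilde W\partial_r\Phi).
\end{equation}

\subsection{The leading order system}

To keep track of the dependence on $X$, we need two more classes:
$$
\cA=\{f\in\cS:\ \partial_Xf\in\mu\cS\},\qquad
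\cC=\cS+\mu^{-1}\partial_X\cS .
$$
We have $\cA\subset\cS\subset\cC$, and all three are stable under
multiplication by $\cA$. The operator $f\mapsto\sigma^{-1}Mf_x$ maps $\cA$ to
$\cS$ and $\cS$ to $\cC$, bijectively on oscillating parts. The unknowns
$(b,v',T')$ and the sources will belong respectively to
$$
\mathcal X=Sd\,\cA\times Nd\,\cS\times(d/z)\cA,\qquad
\mathcal Y=\sigma\big(Sd\,\cS\times Nd\,\cC\times(d/z)\cS\big),
$$
multiplied by an envelope. For a pulse, the leading part of
(\ref{eu})--(\ref{ew}) will be
\begin{equation}\label{leading}
\begin{gathered}
\bb_t+M\bb_x-m^2\bb_{\varphi\varphi}+W_0U'+q_0\kappa/m=0,\qquad
T'_t+MT'_x-m^2T'_{\varphi\varphi}-GW_0=0,\\
W_0=-\kappa\cdot\bb/m,\qquad q_0=BT'-\beta\,\hk^\perp\cdot\bb .
\end{gathered}
\end{equation}
Direct substitution, using (\ref{nu}), shows that it has the explicit solution
\begin{equation}\label{explicit}
\begin{gathered}
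\bb=\big(-U'+(\nu_i+1)S_i\hk_i\big)d_i,\qquad T'=Gd_i,\qquad
W_0=\nu_id_i/\tau,\\
d_i=C_i(r)\,\tau^{\nu_i}\exp(-|\kappa_i|^2S_i^2\tau^3/3)\cos\varphi .
\end{gathered}
\end{equation}
We fix $C_i>0$ by $\av{\nu_id_i^2/\tau}=K_i$, where $d_i$ is repeated in every
window of its family and is zero elsewhere. By (\ref{amplitudes}), the sums of
$\av{W_0\bb}$ and $\av{W_0T'}$ over all families are exactly $F$ and $KG$.

The time profile in (\ref{explicit}), divided by its maximum, is
$$
\omega_i=(\tau/\tau_i)^{\nu_i}\exp\big(-\nu_i((\tau/\tau_i)^3-1)/3\big),\qquad
\tau_i^3=\nu_i/(|\kappa_i|S_i)^2 .
$$
By (\ref{kappa}), $\tau_i$ is within a factor $2$ of $t_j/400$. Since
$\nu_i\ge\Lambda^3/C$, $\omega_i$ is negligible near both ends of the window.
Its logarithm is moderate, and changes only by an element of $\rho\cS$ when
the admissible data change. The {\em envelope} of a pulse is
$a\chi_j\omega_i$, or $a_c\chi_j\omega_3$, with $\omega_i$ computed once and for
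all from $(\beta_0,U_0,G_1)$. The envelope of the ripple is $a$. As
$\sigma d^2=z$, the solution (\ref{explicit}) belongs to $\mathcal X$ times
its envelope.

\begin{Lemma}\label{duhamel}
With sources added on the right, system (\ref{leading}) has a linear solution
operator from $\mathcal Y$ to $\mathcal X$, both multiplied by the envelope.
It is tame in the data.
\end{Lemma}

\subsubsection*{Proof}
The coefficients do not depend on $X$. By (\ref{ksize}), once $(b,v',T')$ is
divided by $(Sd,Nd,d/z)$, all terms other than $M\partial_x$ have coefficients
of size $\sigma$. On oscillating parts, a Neumann series in $\mu$, starting
from the inverse of $M\partial_x$, gives the result.

For the mean in $X$, consider the harmonic $e^{ik\varphi}$, $k\ne0$, and factor
out $\exp(-k^2\int m^2dt)$. Since $m_t=-\kappa\cdot U'$, the homogeneous system
gives
$$
(m^2W_0)_t=|\kappa|^2q_0,\qquad(q_0)_t=\nu_i(\nu_i+1)S_i^2W_0 .
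$$
So $q_0$ is a combination of $\tau^{\nu_i}$ and $\tau^{-\nu_i-1}$, and
$\hk^\perp\cdot\bb$ and $T'$ are obtained by integrating $W_0$. In the scaled
variables, the propagator from $\tau'$ to $\tau\ge\tau'$ is therefore
$\lesssim\omega_i(\tau)/\omega_i(\tau')$. Each derivative in $r$ or in the data
costs only powers of $\Lambda$ and $k$. Duhamel's formula, from the beginning
of the window, concludes the proof.

\subsection{Solution to all orders}

\begin{Proposition}\label{pulses}
For admissible data, (\ref{eu})--(\ref{ephase}) have a solution, tame in the
data, with $(b,v',T')\in a\mathcal X$, $W\in a\sigma d\,\cS$ and
\begin{equation}\label{fluxes}
\av{JW(u',v')}=F+O_\rho\big(a^2(R\cS\times Nz\cS)\big),\qquad
\av{JWT'}=KG+O_\rho(a^2\cS).
\end{equation}
\end{Proposition}

\subsubsection*{Proof}
The unknowns are $(b,v',T')\in\mathcal X$ and $q\in N^2d\,\cC$, for the ripple
and for each pulse, multiplied by their envelopes, and the phases
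$\Phi_1\in\sigma^{1/2}d\,\cA$. We omit the envelopes from the notation.

Every term in the equations of a pulse contains that pulse as a factor, since
windows are disjoint. These equations are solved in the band and window, with
errors that are negligible {\em relative to the envelope}. A pulse is cut off
near the edges of its band and window only when it is inserted in a mean over
$\varphi$, or in the final solution. The errors of this cutoff are negligible,
and are never amplified by Lemma \ref{duhamel}. They are the seeds that the
force supplies.

We now estimate every term, with the help of (\ref{sizes}), (\ref{wallsizes})
and (\ref{ksize}).

\medskip\noindent{\em 1) Basic operations.}
We have $Z_x,Z_r\in\theta\cS$ and $Z_{xx},Z_{xr}\in h\theta\cS$. A power of $J$
belongs to $1+\theta\cS\subset\rho^{-1}\cA$. So it acts as $1+O(\theta)$ on
$\cS$, and costs at most $\rho^{-1}$ on $\cA$ and $\cC$. Because of the delay,
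a derivative in $r$ at frozen $\varphi$ and fixed $t$ costs $\rho^{-4}/z$.

On pulses, $\partial_r$ thus differs from $m\partial_\varphi$ by an operator of
relative size $\rho^6$ that preserves $\cA$, $\cS$ and $\cC$. It is inverted by
a Neumann series. On the oscillating part of a ripple, which is a wall
function, $\partial_r$ differs from $-t_*'\partial_s$ by an operator of relative
size $\rho^4$. So it has an inverse of size $\rho^4z$. Both inverses are local
in $r$.

We define $W$ by (\ref{ediv}) and $p'$ by $\partial_rp'=q/J$. (The mean in $X$
of the ripple of $p'$ enters the equations only through $q$, and is recovered
at the end by integration in $r$.) For the ripple,
$(J^2b)_x\in h\theta Sd\,\cS$ and $q\in\mu^{-1}N^2d\,\cS$, which give
$$
\tilde W\in\rho^3\sigma d\,\cS,\qquad\partial_x\tilde p\in\rho^2\sigma Sd\,\cS .
$$
For a pulse, the terms $(Ju')_x$ and $\Phi_{1x}Ju'_\varphi$ of (\ref{ediv}) have
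relative sizes $1/(\rho\sigma^{1/2}z)$ and $d/z$. Hence
$$
W=W_0+O_\rho(\sigma d\,\cS),\qquad
Jp'_\varphi=q/m+O_\rho(\sigma^{-1/2}N^2d\,\cC).
$$
Moreover $\partial_xp'-\kappa_xp'_\varphi=p'_x+\Phi_{1x}p'_\varphi$ has size
$hN^2d/(\mu\sigma^{1/2})\lesssim\rho^8\sigma Sd$.

By the chain rule, the pulse part of (\ref{ediv}) is equivalent to
$$
(J\varpi)_\varphi=-(Ju')_x-(JW)_r .
$$
We use this formula, with zero mean in $\varphi$, as the definition of $\varpi$.
It agrees with $\cD\Phi$ once (\ref{ephase}) holds. It gives
$\varpi\in\rho^6\sigma\cS$. As $hSd=(d/z)\sigma/\mu$, we obtain
\begin{equation}\label{nonlinear}
\cD':\ \cA\to\rho^6\sigma\cS,\qquad\cD':\ \cS\to\rho^6\sigma\cC .
\end{equation}
Finally, by (\ref{laplace}) and $|\kappa|\lesssim\rho\sigma^{1/2}$, the operator
$\Delta-m^2\partial_\varphi^2$ maps $\cS$ to $\rho\sigma\cS$, for pulses and
ripples alike.

\medskip\noindent{\em 2) The vertical equation.}
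We claim that (\ref{ew}) reads
\begin{equation}\label{hydro}
q=BT'-\beta b+O_\rho(N^2d\,\cC).
\end{equation}
The centrifugal term is
$$
2MJ^2Z_{xx}b=\beta b+2M\big(J^2Z_{xx}-\av{J^2Z_{xx}}_X\big)b .
$$
In the last product, the first factor has zero mean in $X$ and $b\in Sd\,\cA$.
Its size is $h^{-3}\theta Sd\asymp\rho N^2d/\mu$, so it lies in $\rho N^2d\,\cC$.
The same argument applies to $J^2u'^2Z_{xx}$, with an extra factor $d/(\rho z)$.
Next, $J^2\cD(JW)\in\rho^{-1}\sigma^2d\,\cC\subset\rho N^2d\,\cC$. The other terms
are estimated in $\cS$. Relative to $N^2d$, their sizes are at most
$$
\begin{array}{c|c|c|c|c|c}
(J^2-1)BT'&Z_x^2q&Z_x\partial_xp'&uWZ_{xr}&\Delta(JW)&\Delta(Z_xu')-Z_x\Delta u'\\
\hline
\theta&\theta/\rho&\rho^3&\rho&\rho^2&\rho h\sigma^{-1/2}
\end{array}
$$
This proves (\ref{hydro}). For a pulse we may replace $\beta b$ by
$\beta\,\hk^\perp\cdot\bb$, because $\beta$ contains a wall function and the
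relative change is $N^2/S^2\lesssim\theta^2$. So $q=q_0+O_\rho(N^2d\,\cC)$.

\medskip\noindent{\em 3) The transport equations.}
By admissibility, $\bar u_r$, $\bar v_r$, $\bar T_r$ differ from the components
of $(U',-G)$ by $O_\rho(S\cS\times N\cS\times z^{-1}\cS)$. Moreover
$$
Ju'\bar v_x\in\frac{\sigma Nd}{\rho^2\sigma z}\,\cC,\qquad
Ju'\bar T_x\in\rho\sigma\frac dz\,\cS,\qquad
Z_xq\in\frac\theta{\rho^2}\sigma Sd\,\cS .
$$
By steps 1 and 2, $J\partial_yp'=\kappa_yq_0/m+O_\rho(\sigma Nd\,\cC)$ for a
pulse. Likewise $\kappa_xp'_\varphi=\kappa_xq_0/m+O_\rho(\sigma Sd\,\cS)$. Indeed
$\kappa_x\sigma^{-1/2}N^2d\lesssim(N/S)^2\sigma Sd$, and the losses $\mu^{-1}$ and
$\rho^{-1}$ occur only with wall functions, for which $(N/S)^2\lesssim\theta^2$.
The nonlinear terms are handled by (\ref{nonlinear}).

Thus (\ref{eu})--(\ref{eT}) become, for each pulse, system (\ref{leading}) with
a source $O_\rho(\mathcal Y)$. For the ripple they become
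$f_t+Mf_x=O_\rho(\mathcal Y)$, where $f=(b,v',T')$ and the source has zero mean
in $s$. This operator is inverted from $\mathcal Y$ to $\mathcal X$ by
integration in $s$ for the mean in $X$, and by a Neumann series for the
oscillating part.

\medskip\noindent{\em 4) The phase, and conclusion.}
Relative to $\sigma^{3/2}d$, the first two terms on the right of (\ref{ephase})
have sizes $\theta z/d\lesssim h^2$ and $1/(\rho\sigma d)\lesssim\rho^9$. The last
one is a tame function of the ripple, and depends on $\Phi_1$ only through
terms $O_\rho$. The same holds for $(J-1)\Phi_{1t}$. We solve for
$\Phi_1\in\sigma^{1/2}d\,\cA$ as for the ripple, integrating from the beginning
of the window.

The system now has the form required in Subsection 2.3: each pulse is
(\ref{explicit}) plus $O_\rho(\mathcal X)$, the ripple is $O_\rho(\mathcal X)$,
and $q$, $\Phi_1$ are tame functions of these, plus terms $O_\rho$. So it has a
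solution. Formula (\ref{fluxes}) follows from the fluxes of (\ref{explicit}).

\section{The averaged equations}

It remains to choose the background so that the mean of (\ref{wall}) in
$(s,\varphi)$ holds as well, down to the plate. By (\ref{ediv}), this mean is the
steady system (\ref{wall}) for $(\bar u,\bar v,\bar w,\bar T)$, with sources
$f_u,f_v,f_w,f_T$ added on the right, where for instance
$$
f_T=-J^{-1}\big(\av{Ju'T'}_x+\av{JWT'}_r\big).
$$
Averages do not depend on $s$, so the delay no longer affects their
derivatives. We use Proposition \ref{pulses}, the formula $w'=u'Z_x+JW$, and
the identities $\sigma d^2=z$ and $h\theta Sd^2=1/\rho$. They give
\begin{equation}\label{sources}
f_u\in\rho^{-1}S\cS,\qquad f_w\in\rho^{-1}S\cS,\qquad
f_v\in a^2\mu^{-1}N\cS,\qquad f_T\in(\rho z)^{-1}\cS .
\end{equation}

\subsection{The unknowns}

We take $\bar u=\Psi_z$ and $\bar w=-\Psi_x$, with
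$$
\Psi=\int_0^zM+\psi(X,z),\qquad\psi\in\psi_0+\rho\cP,
$$
where $U_1$ satisfies condition 2) of Definition \ref{admissible} on $z\ge0$,
and $U_1(0)=0$. For $r\ge1/4$, define $\hat Z$ by $\Psi(x,r+\hat Z)=\int_0^rM$.
Since $\theta/h^2\lesssim h^{3/4}$, Taylor's formula gives
$$
\hat Z=-\psi/M_0+O_\rho(\theta\cS),
$$
the remainder containing a wall function. Put $Z=\chi\hat Z$. The second
condition in the definition of $\cP$ says that $(\psi/M_0)_z\in\theta\cS$, so
$Z$ satisfies condition 1). The change of variable from $z$ to $r$ moves points
by $\lesssim h^{7/4}$, and only where $z\ge1/4$. It is tame and preserves all our
classes and weights. In the new variables
$$
\Psi=\int_0^rM+\hat\psi,\qquad\hat\psi\in h^{-5}\theta(r+h)\cS,\qquad
\hat\psi=0\ \hbox{ for }r\ge1/3 .
$$
So the velocity has the form (\ref{back}) for $r\ge1/3$. We take $\bar v$ and
$\bar T$ as in (\ref{back}) for all $r\ge0$, with
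$$
T_1=T_{in}+T_{out},\qquad T_{in}\in h^{-1}\theta\cS_{in},\qquad
T_{out}\in\rho\mu\cS,
$$
where $T_{out}$ has zero mean and vanishes for $r\le1/4$. For $r\le1/2$ we have
$V_1=0$, $K=0$ and $G\in1+\rho\cS$. The unknowns are
$\psi,U_1,V_1,F,T_{out},G,T_{in}$.

\subsection{The momentum equations}

The equations for $\bar u$ and $\bar w$ hold, for some pressure, as soon as the
oscillating part of the vorticity equation holds and the mean vertical flux of
$x$-momentum is constant. For these two conditions we use the variables
$(X,z)$.

The first one says that $\cL\psi$ is the oscillating part of
$$
(\psi_x\Delta\psi_z-\psi_z\Delta\psi_x)+(U_1''\psi_x-U_1\Delta\psi_x)
+(\Delta^2\psi-\psi_{zzzz})-B\bar T_x+(\partial_zf_u-\partial_xf_w).
$$
Relative to the weight $h^{-7}\theta/(z+h)$ of $\cR$, these five terms are at
most of sizes $\theta/h^2$, $h^{1/4}$, $h$, $h$ and $1/(\sigma z)$, the last by
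(\ref{sources}). By Proposition \ref{OS}, it is therefore enough to solve an
equation
\begin{equation}\label{A1}
\psi=\psi_0+O_\rho(\cP).
\end{equation}

We impose the second condition in the form
$$
-M'+\Sigma+\av{\av{u'w'}}_X=-R,\qquad\Sigma=-\av{\psi_z\psi_x}_X .
$$
For $z\ge2hY$, we have $M_0\Sigma=-\av{(M_0\psi_z-M_0'\psi)\psi_x}_X$. Using this
there, and the size of $\psi$ near the plate, we get
$\Sigma\in R^2\theta^2\cS\subset Rh^{3/2}\cS$.

Next, $\av{u'w'}=\av{JWu'}+Z_x\av{u'^2}$. The last term has size
$a^2R/(\rho hz)$. But $Z_x$ has zero mean at fixed $r$, the oscillating part of
$\av{u'^2}$ has relative size $\theta$, and passing from fixed $r$ to fixed $z$
makes a relative change $\lesssim h^{7/4}$. So the mean of this term is in
$a^2Rh^{3/4}\rho^{-1}\cS$. By (\ref{fluxes}),
$\av{\av{u'w'}}_X=F\cdot e_x+O_\rho(a^2R\cS)$.

Fix $\alpha_5\in C_c^\infty(1,2)$ with unit integral, and let
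$\Sigma_0=\int_0^1(1-a^2)\Sigma\,dz$. Since $F_0=U_0'-Re_x$, the flux condition
follows from two equations of the form
\begin{equation}\label{A2}
\begin{aligned}
U_1'&=(1-a^2)\Sigma-\Sigma_0\alpha_5=O_\rho(Rh^{5/4}\cS),\\
(F-F_0)\cdot e_x&=-a^2\Sigma-\Sigma_0\alpha_5+O_\rho(a^2R\cS)=O_\rho(a^2R\cS).
\end{aligned}
\end{equation}
Notice that $U_1$ then vanishes for $z\ge2$, as required.

For $\bar v$ we use the variables $(X,r)$. The equation is
$MV_{1x}=J\Delta\bar v+Jf_v$. Its oscillating part and (\ref{sources}) determine
$V_1$ as a tame function with values in $a^2N\sigma^{-1}\cS$. By (\ref{laplace}),
its mean holds if
$$
\big\langle\av{JWv'}-J^{-1}(1+Z_x^2)\bar v_r+Z_x\bar v_x\big\rangle_X=0 .
$$
Recall that $U_0\cdot e_y$ vanishes outside the core, and that its derivative is
$F_0\cdot e_y$. So these two equations read
\begin{equation}\label{A3}
V_1=O_\rho\big(a^2N(\rho\sigma)^{-1}\cS\big),\qquad
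(F-F_0)\cdot e_y=O_\rho(a^2Nz\cS).
\end{equation}

\subsection{The heat equation}

In the variables $(X,r)$, the averaged heat equation is
$$
(M+\hat\psi_r)\bar T_x-\hat\psi_x\bar T_r=J\Delta\bar T+Jf_T .
$$
We split its oscillating part in two. First, we ask that $M\partial_xT_{out}$ be
the oscillating part of $J\Delta(\bar T-T_{in})+Jf_T$. This vanishes for
$r\le1/4$ and belongs to $(\rho z)^{-1}\cS$. Since
$h^3/(\rho z)=\mu/(\rho\sigma z)$, we get
\begin{equation}\label{A4}
T_{out}=O_\rho(\rho\mu\cS).
\end{equation}
The remaining terms are negligible for $r\ge1/3$. They give
\begin{equation}\label{A5}
M_0\partial_xT_{in}-\partial_r^2T_{in}
=-G\hat\psi_x+O_\rho\big(h^{-4}\theta(r+h)\cS_{in}\big).
\end{equation}
The remainder is the oscillating part of
$$
\hat\psi_xT_{1r}-\hat\psi_rT_{1x}-U_1\partial_xT_{in}
+(J\Delta-\partial_r^2)T_{in},
$$
whose relative size is $\lesssim h^{3/4}$. Lemma \ref{airy} inverts the left-hand
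side of (\ref{A5}) in the class of $T_{in}$, with $T_{in}=0$ on the plate.

The mean of the heat equation holds if the total flux is $1$, that is,
$$
\big\langle\av{JWT'}-\hat\psi_xT_1-J^{-1}(1+Z_x^2)\bar T_r+Z_x\bar T_x
\big\rangle_X=1 .
$$
Here $\hat\psi_xT_1\in h^{-5}\theta^2\cS\subset h^{1/2}\cS$. By (\ref{fluxes}), this
condition is
\begin{equation}\label{A6}
G(1+K)=1+O_\rho(\cS),
\end{equation}
and Lemma \ref{algebra} solves it for $G$.

Equations (\ref{A1})--(\ref{A4}), followed by (\ref{A6}) and (\ref{A5}), form a
system to which the principle of Subsection 2.3 applies. Its solution, together
with the fluctuations of Proposition \ref{pulses}, solves (\ref{wall}) up to
negligible terms. At $z=0$ all boundary conditions hold, except for the slip
$\psi_z(X,0)$.

\subsection{End of the proof of Theorem \ref{main}}

\subsubsection*{The upper plate}
System (\ref{wall}) is invariant under $(x,y,z)\mapsto(-x,-y,H-z)$,
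$\bu\mapsto-\bu$, $T\mapsto\hbox{constant}-T$. Outside the core, the wind and the
bands have this symmetry. We choose the same wave vectors, periods, windows and
delay near the two plates. Near the upper plate we take the mirror image of the
solution built near the lower one.

At distances larger than $h^{-3}$ from both plates, wall functions are
negligible and the delay is constant. There the construction is local in $z$.
It depends on the moving frame only through the additive constant in the phase
of each pulse, which is free. So, by uniqueness, the two constructions agree
modulo negligible terms where they overlap, and we glue them. The temperature
drop is
$$
\Theta=\int_0^HG\,dz=\Theta_0(1+o(1)).
$$

\subsubsection*{Choice of the parameters}
By Proposition \ref{OS} and (\ref{A1}), the slip is
$Rh^{7/4}\Re(\Xi\tilde D_1e^{iX})$, where $\tilde D_1=D_1+o(1)$. For each $h$, the
map
$$
(\lambda,\xi,B/B_0)\mapsto\big(\tilde D_1,\ B\Theta H^3/\Ra-1\big)
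\in\mathbb C\times\mathbb R
$$
is continuous on the ball. As $h\to0$, it converges uniformly to
$$
\big(\lambda^{1/3}(1+\delta)\Gamma(\xi)-1,\ B/B_0-1\big).
$$
This limit vanishes at the center, where its Jacobian is invertible, because
$\Gamma(\xi_*)>0$ and $\Im\Gamma'(\xi_*)>0$. If the ball is small enough,
Brouwer's degree gives a zero for every small $h$. For these parameters there
is no slip on either plate, and the Rayleigh number is exactly $\Ra$.

\subsubsection*{Return to the original variables}
Each derivative in the physical variables, and the dilation by $H$, cost only a
fixed power of $h$. So we obtain smooth fields on $\mathbb R\times D$, bounded by
a power of $\Ra$ in each $C^k$, that solve (\ref{NSB}) with errors $O(\Ra^{-k})$ in
$C^k$ for every $k$, uniformly in time. The negligible errors in the divergence
and in the boundary values of $\bu$ are removed by solving a steady Stokes
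problem at each time. What is left in the evolution equations is, by definition,
$(\mathbf f,f_0)$.

In wall units, $G$ is positive, $G=1+o(1)$ for $\bar z\le1/2$, and
$T_{in}\lesssim h^{3/4}\bar z$. The terms $T_{out}$ and $T'$ tend uniformly to $0$
and vanish for $\bar z\le1/4$. Hence $-\Theta\le T\le0$, which means $0\le T\le1$
in the original variables.

The horizontal mean of the heat flux through the lower plate is
$(1+o(1))H/\Theta$ at all times. Multiplying the heat equation in (\ref{NSB}) by
$1-z$ and averaging, we see that $\Nus$ differs from this by a negligible amount.
Therefore
$$
\Nus\ge\frac{h^{-9+42\eta}}{C\Lambda^5}\ge\Ra^\gamma
$$
for large $\Ra$, by the choice of $\eta$. This proves Theorem \ref{main}.

\begin{thebibliography}{CGHP}
\bibitem[ABC]{ABC} L. Alp\"oge, T. Buckmaster, M. Coiculescu,
{\it Finite-time singularity formation for the three-dimensional Euler
equations,} {\sl arXiv:2611.26772.}
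\bibitem[Br]{Br} Y. Brenier,
{\it Optimal transport, convection, magnetic relaxation and generalized
Boussinesq equations,} {\sl J. Nonlinear Sci. 19 (2009) 547-570.}
\bibitem[CM]{CM} S. Chanillo, A. Malchiodi,
{\it Sharp bounds on the Nusselt number in Rayleigh-B\'enard convection,}
{\sl Invent. Math. (2025).}
\bibitem[CWZ]{CWZ} Q. Chen, D. Wu, Z. Zhang,
{\it Tollmien-Schlichting waves near neutral stable curve,}
{\sl arXiv:2502.02258.}
\bibitem[CGHP]{CGHP} S. Chernyshenko, P. Goulart, D. Huang,
A. Papachristodoulou,
{\it Polynomial sum of squares in fluid dynamics: a review with a look ahead,}
{\sl Phil. Trans. R. Soc. A 372 (2014) 20130350.}
\bibitem[CNO]{CNO} A. Choffrut, C. Nobili, F. Otto,
{\it Upper bounds on Nusselt number at finite Prandtl number,}
{\sl J. Differential Equations 260 (2016) 3860-3880.}
\bibitem[CMZ]{CMZ} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa,
{\it Finite time singularities of smooth solutions for the 2D incompressible
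porous media (IPM) equation with a smooth source,} {\sl preprint, 2024.}
\bibitem[Cr]{Cr} A. Craik,
{\it Wave-induced longitudinal-vortex instability in shear flows,}
{\sl J. Fluid Mech. 125 (1982) 37-52.}
\bibitem[CC]{CC} A. Craik, W. Criminale,
{\it Evolution of wavelike disturbances in shear flows: a class of exact
solutions of the Navier-Stokes equations,}
{\sl Proc. R. Soc. Lond. A 406 (1986) 13-26.}
\bibitem[CL]{CL} A. Craik, S. Leibovich,
{\it A rational model for Langmuir circulations,}
{\sl J. Fluid Mech. 73 (1976) 401-426.}
\bibitem[DC]{DC} C. Doering, P. Constantin,
{\it Variational bounds on energy dissipation in incompressible flows.
III. Convection,} {\sl Phys. Rev. E 53 (1996) 5957-5981.}
\bibitem[DOR]{DOR} C. Doering, F. Otto, M. Reznikoff,
{\it Bounds on vertical heat transport for infinite-Prandtl-number
Rayleigh-B\'enard convection,} {\sl J. Fluid Mech. 560 (2006) 229-241.}
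\bibitem[DR]{DR} P. Drazin, W. Reid,
{\it Hydrodynamic stability,} {\sl Cambridge University Press, 1981.}
\bibitem[FP]{FP} J. F\"oldes, J.H. Park,
{\it A lower bound on the Nusselt number in stochastically forced
Rayleigh-B\'enard convection,} {\sl arXiv:2611.32984.}
\bibitem[GGN]{GGN} E. Grenier, Y. Guo, T. Nguyen,
{\it Spectral instability of characteristic boundary layer flows,}
{\sl Duke Math. J. 165 (2016) 3085-3146.}
\bibitem[HS]{HS} P. Hall, F. Smith,
{\it On strongly nonlinear vortex/wave interactions in boundary-layer
transition,} {\sl J. Fluid Mech. 227 (1991) 641-666.}
\bibitem[Ho]{Ho} L. Howard,
{\it Heat transport by turbulent convection,}
{\sl J. Fluid Mech. 17 (1963) 405-432.}
\bibitem[Kr]{Kr} R. Kraichnan,
{\it Turbulent thermal convection at arbitrary Prandtl number,}
{\sl Phys. Fluids 5 (1962) 1374-1389.}
\bibitem[KH]{KH} R. Krishnamurti, L. Howard,
{\it Large-scale flow generation in turbulent convection,}
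{\sl Proc. Natl. Acad. Sci. USA 78 (1981) 1981-1985.}
\bibitem[Ku]{Ku} A. Kumar,
{\it Three dimensional branching pipe flows for optimal scalar transport
between walls,} {\sl Nonlinearity 37 (2024).}
\bibitem[LWZ]{LWZ} H. Li, Y. Wang, Z. Zhang,
{\it Neutral curves and traveling waves in plane Poiseuille flow,}
{\sl arXiv:2607.21265.}
\bibitem[Ma]{Ma} W. Malkus,
{\it The heat transport and spectrum of thermal turbulence,}
{\sl Proc. R. Soc. Lond. A 225 (1954) 196-212.}
\bibitem[OA]{OA} OpenAI,
{\it Finite time blowup for Navier-Stokes,} {\sl preprint, 2026.}
\bibitem[OS]{OS} F. Otto, C. Seis,
{\it Rayleigh-B\'enard convection: improved bounds on the Nusselt number,}
{\sl J. Math. Phys. 52 (2011) 083702.}
\bibitem[PS]{PS} W. Phillips, Q. Shen,
{\it A family of wave-mean shear interactions and their instability to
longitudinal vortex form,} {\sl Stud. Appl. Math. 96 (1996) 143-161.}
\bibitem[TD]{TD} I. Tobasco, C. Doering,
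{\it Optimal wall-to-wall transport by incompressible flows,}
{\sl Phys. Rev. Lett. 118 (2017) 264502.}
\bibitem[WGD]{WGD} B. Wen, D. Goluskin, C. Doering,
{\it Steady Rayleigh-B\'enard convection between no-slip boundaries,}
{\sl J. Fluid Mech. 933 (2022) R4.}
\end{thebibliography}
\end{document}
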